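# Closing the Detection Loophole with Three and Five Qubits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Bell tests in which each party measures one qubit with a detector that fires with probability $\eta$. A local hidden variable can imitate quantum statistics by choosing which observations to withhold, and the best threshold previously known for $N$ qubits is $2/(N+1)$. Pál and Vértesi conjectured that the three-qubit value $1/2$ cannot be improved with any number of settings. We disprove the conjecture: weakly entangled GHZ states violate a Bell inequality at every $\eta>2/5$. We also give a fixed five-qubit state that violates a Bell inequality at every $\eta>0$, and that has no exact classical simulation with bounded communication. Both results use projective measurements and, for each $\eta$, finitely many settings.

## 1 Introduction

A Bell test asks whether the data recorded in separated laboratories could have come from shared classical instructions. The data are rarely complete, because particles are lost and detectors fail to fire. A classical adversary can exploit this. She instructs each device to stay silent when the chosen measurement is inconvenient, and she succeeds if her omissions look like random losses. This is the detection loophole, and closing it requires a detection efficiency above a threshold that depends on the experiment.

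We ask how low the threshold can be when each laboratory holds a single qubit. Eberhard (1993) showed that two qubits suffice at every efficiency above $2/3$. Pál and Vértesi (2015a) reached $1/2$ with three qubits, and conjectured that no three-qubit state does better with any number of measurements. They later reached $2/(N+1)$ with $N$ qubits (Pál and Vértesi 2015b). In all single-qubit constructions that we know of, the number of parties must grow without bound as the efficiency goes to zero.

Our approach is to study the adversary's problem when the number of settings is very large. Linear programming is then impractical, but the problem has a limit in which her instructions are subsets of $\mathbb Q$ or functions on $\mathbb C$. Outcomes of quantum probability zero become equations that her instructions must avoid. Additive combinatorics and Fourier analysis determine how costly this is for her.

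Our first result, Theorem 1, disproves the conjecture. For every $\eta>2/5$, a state proportional to $\epsilon|000\rangle-|111\rangle$ violates a Bell inequality at efficiency $\eta$. We solve the associated limit problem exactly, and $2/5$ is its threshold.

Our second result, Theorem 5, shows that with five qubits the threshold is zero. The state
$$|\chi\rangle=\tfrac12\big(|10000\rangle+|01000\rangle+|00101\rangle+|00011\rangle\big)$$
violates a Bell inequality at every positive efficiency. Only the set of measurements changes with $\eta$.

The states and settings are explicit. However, both proofs use compactness, and we give no bound on the number of settings needed at a given efficiency.

### 1.1 Related literature

Pearle (1970) showed that rejecting data lets a local model reproduce quantum correlations. One response is to raise the local dimension. Massar (2002) obtains thresholds exponentially small in the dimension, and Vértesi, Pironio and Brunner (2010) reach about $0.618$ with two four-level systems and four settings.

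Another response is to add parties. Larsson and Semitecolos (2001) obtain $N/(2N-1)$ with two settings per party, which is optimal for two settings (see also Massar and Pironio 2003). Buhrman et al. (2003) and Pál, Vértesi and Brunner (2012) drive the threshold to zero by letting the numbers of parties and settings grow. To our knowledge, $2/(N+1)$ is the best previous bound for $N$ qubits. We improve it for $N=3$ and for every $N\ge5$. Our three-qubit construction takes from Eberhard (1993) and Pál and Vértesi (2015b) the use of nearly product states, with measurement angles that vanish at different rates.

The closest work to our second result is de Gois, Santos and Vieira (2026). They prove that two entangled four-level systems cannot be simulated with bounded communication, and their argument applies to lossy detectors as well. We follow their strategy, which is to show that a classical average that vanishes where the quantum probability does must also have zero slope there. Their estimate uses measurements on four-level systems. The new ingredients here are the state $\chi$ and a five-linear estimate that works with single-qubit measurements.

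Finally, the three-qubit proof uses the sumset inequality of Kneser (1956) and the correspondence principle of Furstenberg (1981). Transferring Kneser's inequality to ergodic actions is a known technique (Griesmer 2013; Björklund and Fish 2019), and we include a proof of the version we need.

## 2 Model

**States and settings.** There are $N$ parties, who share a state $\psi\in(\mathbb C^2)^{\otimes N}$. A setting is a unit vector $u\in\mathbb C^2$, standing for the measurement $\{|u\rangle\langle u|,\,1-|u\rangle\langle u|\}$. We label settings by $z\in\mathbb C$, with
$$\langle u|=\frac{\langle0|+z\langle1|}{\sqrt{1+|z|^2}}.$$
An *experiment* consists of $\psi$ and a finite set $X_i$ of settings for each party. For a set $I$ of parties, $P_I(u_I)$ is the probability that each $i\in I$ obtains the outcome $u_i$ with perfect detectors. We omit $I$ when it contains every party.

**Losses.** Each detector fires independently with probability $\eta$. A party *reports* if its detector fires and the outcome is $u_i$. Otherwise it is silent.

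**Instructions.** With finitely many settings, all local randomness can be absorbed into the hidden variable (Fine 1982). An instruction therefore lists the settings $S_i\subseteq X_i$ on which each party will report.

### 2.1 Local models

**Definition 2.1.** A *local model at efficiency $\eta$* is a random instruction $(S_1,\dots,S_N)$ such that, for all $I$ and all settings,
$$\Pr(u_i\in S_i\text{ for all }i\in I)=\eta^{|I|}P_I(u_I).$$

By inclusion–exclusion, these probabilities determine the joint distribution of reports and silences. If there is no local model, a hyperplane separates that distribution from the local polytope, so the experiment violates a Bell inequality with no data discarded. Recording non-detection as a third outcome cannot restore locality, since outcomes can be merged locally.

Let $\eta_N^*$ be the infimum of the efficiencies at which some $N$-qubit experiment has no local model. It is nonincreasing in $N$, because a party can be ignored.

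### 2.2 Examples

#### 2.2.1 Two qubits

We first recall Eberhard's argument. Take the state proportional to $\epsilon|00\rangle-|11\rangle$ and the settings $z=0$ and $z=\sqrt\epsilon$. Let $\beta,\beta'$ indicate that the first party reports on these settings, and let $\gamma,\gamma'$ do so for the second. The amplitude is proportional to $\epsilon-z_1z_2$, so $\beta'\gamma'=0$ almost surely. For any four bits,
$$\beta'\gamma'=0\quad\Longrightarrow\quad\beta(1-\gamma')+\gamma(1-\beta')-\beta\gamma\ge0. \tag{1}$$
This is a case of the inequality of Clauser and Horne (1974). The expectation of the expression in (1) is $\epsilon^2(2\eta-3\eta^2+O(\epsilon))$, so $\eta_2^*\le2/3$.

#### 2.2.2 A three-qubit extension

Now take $\psi_\epsilon=(\epsilon|000\rangle-|111\rangle)/\sqrt{1+\epsilon^2}$. For real settings,
$$P(z_1,z_2,z_3)=\frac{(\epsilon-z_1z_2z_3)^2}{(1+\epsilon^2)\prod_l(1+z_l^2)},\qquad
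P_{ij}(z_i,z_j)=\frac{\epsilon^2+z_i^2z_j^2}{(1+\epsilon^2)(1+z_i^2)(1+z_j^2)}. \tag{2}$$

Define the experiment $\mathcal E_n$ as follows. Set $\epsilon=2^{-n^2}$, and use as *labels* the multiples of $1/n!$ in $(0,n/2)$. For each label $x$, each party has

- an *$A$-setting* $z=\epsilon\,2^{nx}$, and
- a *$C$-setting* $z=2^{-nx}$.

These settings are distinct, and every element of $\mathbb Q_+$, the positive rationals, is a label for all large $n$. In the three-qubit problem, $(i,j,k)$ always denotes an ordering of the parties.

Call a pair of settings for two different parties an *anchor* if both are $A$-settings, or if one is an $A$-setting $a$ and the other is a $C$-setting $b>a$. With labels held fixed, every $z$ tends to $0$ as $n\to\infty$, and $z_iz_j/\epsilon\to0$ for an anchor. Equation (2) then gives two facts.

**Observation 1.** *An anchor has $P_{ij}/\epsilon^2\to1$. An anchor together with any setting of the remaining party has $P/\epsilon^2\to1$.*

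**Observation 2.** *If party $i$ uses the $A$-setting $b+c$, and parties $j$ and $k$ use the $C$-settings $b$ and $c$, then $P=0$.*

Thus each $A$-setting of one party leaves the other two facing Eberhard's test. The adversary must pass all of these tests at once.

## 3 Three qubits

**Theorem 1 (Three qubits).** *For every $\eta>2/5$ and all sufficiently large $n$, the experiment $\mathcal E_n$ has no local model at efficiency $\eta$. Hence $\eta_3^*\le2/5$.*

### 3.1 The limit model

A *configuration* consists of subsets $A_i,C_i\subseteq\mathbb Q_+$ for $i=1,2,3$. They list the $A$-settings and $C$-settings on which each party reports.

**Definition 3.1.** A *limit model with budget $B$* is a $\sigma$-finite measure $\mu$ on configurations such that:

a. each anchor is reported on a set of measure $B$;

b. each anchor, together with any one setting of the remaining party, is reported on a set of measure $1$;

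c. almost every configuration has $(C_j+C_k)\cap A_i=\emptyset$ for all $(i,j,k)$.

**Proposition 2 (Limit).** *If $\mathcal E_n$ has a local model at efficiency $\eta>0$ for infinitely many $n$, then there is a limit model with budget $1/\eta$.*

**Proposition 3 (Budget).** *A limit model with budget $B$ exists if and only if $B\ge5/2$.*

Together these propositions give Theorem 1. Appendix A proves the first, and Appendix B proves the lower bound in the second.

To see that $5/2$ is attainable, use the following configurations, in which all unlisted sets are empty.

| Mass | Configuration | One for each |
|---|---|---|
| $1$ | $A_1=A_2=A_3=\mathbb Q_+$ | (a single configuration) |
| $1$ | $A_i=A_k=C_j=\mathbb Q_+$ | $j$ |
| $1/2$ | $A_i=\{a\}$, $C_j=(a,\infty)$, $C_k=\mathbb Q_+$ | $(i,j,k)$ and $a$ |
| $1/2$ | $A_i=\{a\}$, $C_j=(a,\infty)$, $C_k=(0,a]$ | $(i,j,k)$ and $a$ |

Each satisfies (c). A triple with at least two $A$-settings is reported in exactly one configuration, from the first two rows. Any other triple containing an anchor is reported in exactly two configurations, from the last two rows. This gives (b). An anchor of two $A$-settings has mass $2$, and any other anchor has mass $1+3/2$. For any $B\ge5/2$, we obtain (a) by adding configurations that report one anchor and nothing else.

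The construction shows two costs. The adversary pays $3/2$ to pass Eberhard's test, and $1$ to cover the triples with two $A$-settings. The lower bound says that she cannot save by using the same configurations for both purposes.

### 3.2 A sumset inequality

Covering the triples with two $A$-settings forces the adversary to use sets of positive density, and (c) restricts such sets.

**Definition 3.2.** An *averaging sequence* is a sequence of finitely supported probability measures $\nu_n$ on $\mathbb Q_+$ such that $\min\operatorname{supp}\nu_n\to\infty$ and $\sum_{x\in\mathbb Q}|\nu_n(x+h)-\nu_n(x)|\to0$ for every $h\in\mathbb Q$. The *density* of a set $S$ is $\lim_n\nu_n(S)$, when this exists.

The uniform measures on the multiples of $1/n!$ in $[n,2n)$ are an example.

**Lemma 4 (Sumsets).** *Fix an averaging sequence. Suppose $A,C,C'\subseteq\mathbb Q_+$ have densities $p,q,q'$ and satisfy $(C+C')\cap A=\emptyset$. Suppose also that $A\cap(C+h)$ and $A\cap(C'+h)$ have densities $t(h)$ and $t'(h)$ for every $h\in\mathbb Q_+$. Then the limits*
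$$\sigma=\lim_n\sum_h\nu_n(h)t(h),\qquad\sigma'=\lim_n\sum_h\nu_n(h)t'(h)$$
*exist, and*
$$p(q+q'-2qq')-\tfrac12(q\sigma'+q'\sigma)\ \ge\ p^2(q+q'). \tag{3}$$

The left side of (3) is the average slack in (1), so the lemma says that dense configurations waste part of the budget. The proof is in Appendix C.

It matters that $\mathbb Q$ has no proper subgroup of finite index. Over the integers, taking $A=C=C'$ to be the odd numbers would make the left side $1/8$ and the right side $1/4$. This is why the labels have highly divisible denominators.

## 4 Five qubits

For the state $\chi$, the probability that all five parties obtain their designated outcomes is
$$P(z)=\frac{|L(z)|^2}{4\prod_{i=1}^5(1+|z_i|^2)},\qquad L(z)=z_1+z_2+z_5(z_3+z_4). \tag{4}$$
Let $U\subset\mathbb C$ be the square of points whose real and imaginary parts lie in $[-1,1)$. Give each party the set $X^{(n)}$ of the $4n^2$ points of $U$ whose real and imaginary parts are multiples of $1/n$.

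**Definition 4.1.** The *imitation cost* $M_n$ is the least total mass of a nonnegative measure $\mu$ on instructions such that
$$\mu(z_i\in S_i\text{ for all }i)=P(z)\quad\text{for all }z\in(X^{(n)})^5.$$

This is a version of the efficiency bound in communication complexity (Massar 2002; Laplante, Lerays and Roland 2012). Dividing the law of a local model by $\eta^5$ gives such a measure, so a local model can exist only if $M_n\le\eta^{-5}$.

**Theorem 5 (Five qubits).** *$M_n\to\infty$. Hence, for every $\eta>0$ and all sufficiently large $n$, the state $\chi$ with settings $X^{(n)}$ has no local model at efficiency $\eta$. In particular, $\eta_N^*=0$ for all $N\ge5$.*

In the limit, an instruction is a tuple $f=(f_1,\dots,f_5)$ of measurable functions $U\to[0,1]$, extended by zero to $\mathbb C$. We measure how often it reports near the zero set of $L$ by
$$H_f(\tau)=\int_{U^5}k_\tau(L(z))\prod_{i=1}^5f_i(z_i)\,dz,\qquad k_\tau(t)=\frac{e^{-|t|^2/(4\tau)}}{4\pi\tau},\quad\tau>0.$$
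Integrals over $\mathbb C$ are taken with respect to area.

**Lemma 6 (Smoothing).** *Every $H_f$ extends to a continuously differentiable function on $[0,\infty)$, and $|H_f'|\le64\pi^2$.*

**Lemma 7 (Zero slope).** *If $H_f(0)=0$, then $H_f'(0)=0$.*

The corresponding quantum average vanishes at $\tau=0$ and has positive slope there. To match its value, the adversary must use instructions with $H_f(0)=0$. By Lemma 7 these have zero slope, and by Lemma 6 so does any mixture of them with finite mass. Appendix D gives the proofs.

## 5 Relationship to other states and to communication

Theorem 5 uses only the event that every party reports, and it is unaffected by multiplying the probability of that event by a positive constant. It therefore holds for unequal efficiencies. For the same reason, it extends to every state from which $\chi$ can be obtained by local filtering.

**Corollary 8.** *Let $\phi$ be a state of $N\ge5$ qubits. Suppose that $(K_1\otimes\dots\otimes K_N)|\phi\rangle=c\,|\chi\rangle|0\rangle^{\otimes(N-5)}$ for some linear maps $K_i$ and some $c\ne0$. Then $\phi$ violates a Bell inequality at every positive efficiency.*

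**Proof.** Rescale so that $\|K_i\|\le1$, and give the parties $i>5$ the single setting $|0\rangle$. Replace each setting $u$ of party $i$ by $K_i^\dagger u/\|K_i^\dagger u\|$. This is well defined: $K_i^\dagger|0\rangle\ne0$ for $i>5$, and $K_i$ is invertible for $i\le5$ because each one-qubit reduced state of $\chi$ has rank two.

Given a local model for these settings on $\phi$, keep each report independently with probability $\|K_i^\dagger u\|^2$. All parties then report with probability $\eta^N|c|^2P(z)$. Restricting to the event that the parties $i>5$ report gives $M_n\le\eta^{-N}|c|^{-2}$, which fails for large $n$. ∎

**Corollary 9.** *No classical protocol with shared randomness and a bounded number of communicated bits exactly reproduces the statistics of all single-qubit projective measurements on $\chi$.*

**Proof.** Suppose there are at most $M$ possible transcripts. Fix all the randomness and one transcript. The settings that produce this transcript and make every party report form a product set. Summing over transcripts and averaging over the randomness gives $M_n\le M$ for every $n$, contradicting Theorem 5. ∎

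## 6 Conclusion

With many settings, a few qubits tolerate more loss than was expected. Three qubits close the detection loophole at every efficiency above $2/5$, and five close it at every positive efficiency.

We have not improved the known bounds $\eta_2^*\le2/3$ and $\eta_4^*\le2/5$, and we do not show that five is the smallest number of qubits with threshold zero. Proposition 3 shows that $2/5$ is the best value obtainable from the constraints in Definition 3.1, but other three-qubit tests might do better. Finally, each violation survives a sufficiently small amount of noise, but we give no estimate of that amount. Quantitative versions of Theorems 1 and 5 would be needed to assess either test experimentally.

## Appendix A: Convergence to the limit model

**Proof of Proposition 2.** The space of configurations is a countable product of two-point spaces, so it is compact and metrizable. Regard an instruction for $\mathcal E_n$ as a configuration that is silent on all other labels. Let $\mu_n$ be the law of the local model, divided by $\eta^3\epsilon^2$.

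Enumerate the anchors, and let $K_l$ be the event that the $l$th one is reported. The sets $K_l$ and $K_l'=K_l\setminus\bigcup_{m<l}K_m$ are closed and open. By Observation 1, $\mu_n(K_l)\to1/\eta$. A diagonal argument therefore gives a subsequence along which the restriction of $\mu_n$ to each $K_l'$ converges weakly.

Let $\mu$ be the sum of these limits. It is $\sigma$-finite and carried by $\bigcup_lK_l$. If $K$ is a closed and open subset of some $K_l$, then $\mu_n(K)\to\mu(K)$ along the subsequence. Observation 1 now gives (a) and (b).

By Observation 2, the event $\{b\in C_j,\ c\in C_k,\ b+c\in A_i\}$ is null for every $\mu_n$. Its intersection with each $K_l$ is therefore $\mu$-null. There are countably many such events, which gives (c). ∎

## Appendix B: The lower bound on the budget

**Proof of Proposition 3, necessity.** Fix a limit model $\mu$ with budget $B$.

*Step 1: densities.* Enumerate as $R_1,R_2,\dots$ the configuration-dependent sets $A_i$, $C_i$ and $A_i\cap(C_k+h)$, for $i\ne k$ and $h\in\mathbb Q_+$. Take a probability measure $\tilde\mu$ with the same null sets as $\mu$, and any averaging sequence $\nu_n^0$.

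The vectors $(2^{-l}\nu_n^0(R_l))_{l\ge1}$ are bounded in the Hilbert space $\ell^2(L^2(\tilde\mu))$. By weak compactness and Mazur's lemma, there are finite convex combinations $\nu_n$ of $\{\nu_m^0:m\ge n\}$ for which these vectors converge in norm. Passing to a subsequence, each $\nu_n(R_l)$ converges almost everywhere. The resulting $\nu_n$ is still an averaging sequence.

Write $p_i$, $q_i$ and $t_{ik}(h)$ for the densities of $A_i$, $C_i$ and $A_i\cap(C_k+h)$. These are functions of the configuration. By (c) and Lemma 4, $\sigma_{ik}=\lim_n\sum_h\nu_n(h)t_{ik}(h)$ exists almost everywhere.

*Step 2: dense configurations carry mass.* We claim that
$$\int p_ip_kq_j\,d\mu=1. \tag{5}$$
By (a), $\int1_{A_i}(a)1_{C_j}(b)\,d\mu=B$ whenever $b>a$. Average over $b$ with respect to $\nu_n$ and apply Fatou's lemma, then do the same with $a$. This gives
$$\int1_{A_i}(a)\,q_j\,d\mu\le B,\qquad\int p_iq_j\,d\mu\le B\qquad\text{for all }i\ne j.$$
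By (b), for all $a,a',b$,
$$\int1_{A_i}(a)\,1_{A_k}(a')\,1_{C_j}(b)\,d\mu=1.$$
Average and pass to the limit first in $b$, then in $a'$, then in $a$. Dominated convergence applies at each stage, with the integrable bounds $1_{A_i}(a)1_{A_k}(a')$, then $1_{A_i}(a)q_j$, then $p_kq_j$. This proves (5).

*Step 3: the available slack.* For $0<h<a$ and $b,c>a$, consider the function
$$1_{A_i}(a)\Big[1_{C_j}(b)\big(1-1_{C_k}(a-h)\big)+1_{C_k}(c)\big(1-1_{C_j}(h)\big)-1_{C_j}(b)1_{C_k}(c)\Big].$$
When $a\in A_i$, condition (c) gives $1_{C_j}(h)1_{C_k}(a-h)=0$. So by (1) the function is nonnegative almost everywhere. By (a) and (b), its integral is $2(B-1)-1=2B-3$.

Average and pass to the limit in $b$ and $c$, sampled independently, then in $a$, then in $h$. The pointwise limit is
$$q_j(p_i-\sigma_{ik})+p_iq_k(1-q_j)-p_iq_jq_k.$$
By Fatou's lemma at each stage, it is nonnegative with integral at most $2B-3$. Taking the mean with the same expression for $(i,k,j)$ gives
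$$\int\Big[p_i(q_j+q_k-2q_jq_k)-\tfrac12(q_j\sigma_{ik}+q_k\sigma_{ij})\Big]d\mu\le2B-3. \tag{6}$$

*Step 4: comparison.* Apply Lemma 4 with $(A,C,C')=(A_i,C_j,C_k)$. The integrand in (6) is at least $p_i^2(q_j+q_k)$. Sum over the three parties $i$, and regroup the terms by $q_j$:
$$3(2B-3)\ \ge\ \sum_{j=1}^3\int q_j(p_i^2+p_k^2)\,d\mu\ \ge\ 2\sum_{j=1}^3\int q_jp_ip_k\,d\mu\ =\ 6.$$
The last equality is (5). Hence $B\ge5/2$. ∎

## Appendix C: Proof of the sumset inequality

We use the following theorem of Kneser (1956). If $Z$ is a compact connected abelian group with Haar probability measure $|\cdot|$, then
$$|K+K'|\ge\min\{1,|K|+|K'|\}$$
for all nonempty compact $K,K'\subseteq Z$.

We also use the mean ergodic theorem. For a unitary representation $V$ of $\mathbb Q$ and an averaging sequence $\nu_n$, the operators $\sum_h\nu_n(h)V_h$ converge strongly to the projection onto the invariant vectors.

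Fix an averaging sequence, and for $R\subseteq\mathbb Q$ let
$$d^*(R)=\limsup_n\ \sup_{x\in\mathbb Q}\ \nu_n(R-x).$$

**Lemma 10.** *Let $\mathbb Q$ act ergodically by measure-preserving maps $T_h$ on a standard probability space $(Y,m)$. Let $E$ and $D$ have positive measure, and let $R=\{h:m(E\cap T_hD)=0\}$. Then*
$$d^*(R)\le\max\{0,\,1-m(E)-m(D)\}.$$

**Proof.** By the Halmos–von Neumann theorem, the factor generated by the eigenfunctions is a compact metrizable abelian group $Z$ with Haar measure. On it, $h$ acts by adding $\rho(h)$, where $\rho:\mathbb Q\to Z$ is a homomorphism with dense image. The group $Z$ is connected. Otherwise it would have a proper open subgroup, and $\mathbb Q$ would have a nontrivial finite quotient.

Let $e_E,e_D:Z\to[0,1]$ be the conditional expectations of $1_E$ and $1_D$. Then
$$m(E\cap T_hD)=\varphi(\rho(h))+r(h),\qquad\varphi(y)=\int_Ze_E(w)\,e_D(w-y)\,dw.$$
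The function $\varphi$ is continuous and nonnegative. The remainder is $r(h)=\langle V_hv,v'\rangle$, where $V$ is the representation on the orthogonal complement of the eigenfunctions.

Since $V$ has no eigenvectors, $V\otimes\bar V$ has no nonzero invariant vectors. The mean ergodic theorem gives
$$\sup_x\sum_h\nu_n(h)|r(h+x)|^2\le\|v'\|^2\,\Big\|\sum_h\nu_n(h)\,V_hv\otimes\overline{V_hv}\Big\|\to0.$$
Hence $d^*(\{|r|>\delta\})=0$ for every $\delta>0$.

Next, take any sequence $x_n\in\mathbb Q$. The law of $\rho(h+x_n)$, with $h$ drawn from $\nu_n$, converges to Haar measure, because each limit point is invariant under a dense subgroup. Since $\{\varphi\le\delta\}$ is closed,
$$d^*(\{\varphi\circ\rho\le\delta\})\le|\{\varphi\le\delta\}|.$$
Every $h\in R$ has $\varphi(\rho(h))\le\delta$ or $|r(h)|>\delta$. Letting $\delta\to0$ gives $d^*(R)\le|\{\varphi=0\}|$.

It remains to bound $|\{\varphi>0\}|$ from below. Let $W=\{e_E>0\}$ and $W'=\{e_D>0\}$, so that $|W|\ge m(E)$ and $|W'|\ge m(D)$. Local averages over shrinking symmetric neighborhoods $O_l$ of $0$ converge in $L^1$, and so almost everywhere along a subsequence. Along one such subsequence, almost every $w\in W$ satisfies
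$$\frac{|W\cap(w+O_l)|}{|O_l|}\to1,$$
and likewise for $W'$.

If $w\in W$ and $w'\in W'$ are two such points, then $(W-w)\cap(W'-w')$ has positive measure, so $\varphi(w-w')>0$. Take compact sets $K\subseteq W$ and $K'\subseteq W'$ of such points, with measures arbitrarily close to $|W|$ and $|W'|$. Kneser's inequality, applied to $K$ and $-K'$, gives $|\{\varphi>0\}|\ge\min\{1,m(E)+m(D)\}$. ∎

**Proof of Lemma 4.** Regard $y_0=(1_A,1_C,1_{C'})$ as a point of $(\{0,1\}^3)^{\mathbb Q}$. Let $(T_hy)(x)=y(x+h)$, and let $Y$ be the closure of the orbit of $y_0$. Let $E,D,D'\subseteq Y$ be the closed and open sets on which the first, second and third coordinate of $y(0)$, respectively, equals $1$.

Take a weak limit point $m$ of the measures $\sum_a\nu_n(a)\delta_{T_ay_0}$. It is invariant, and
$$m(E)=p,\quad m(D)=q,\quad m(D')=q',\quad m(E\cap T_hD)=t(h),\quad m(E\cap T_hD')=t'(h).$$
Let $m=\int m_\theta\,d\theta$ be its ergodic decomposition, and write $p_\theta,q_\theta,q'_\theta$ for the $m_\theta$-measures of $E,D,D'$. By the mean ergodic theorem, $\sigma$ and $\sigma'$ exist, with
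$$\sigma=\int p_\theta q_\theta\,d\theta,\qquad\sigma'=\int p_\theta q'_\theta\,d\theta.$$
If $q'=0$, then $\sigma'=0$ and (3) reads $pq\ge p^2q$, which holds. The case $q=0$ is symmetric. So assume $q,q'>0$.

Let $Q=d^*(C)$ and $Q'=d^*(C')$. Both are positive. The continuous function $\sum_h\nu_n(h)1_D\circ T_h$ is at most $\sup_x\nu_n(C-x)$ on the orbit of $y_0$, and hence on $Y$. Integrating it against $m_\theta$ gives $q_\theta\le Q$. Similarly, $q'_\theta\le Q'$.

If $h\in C'$, then $A\cap(C+h)$ is empty. The open set $E\cap T_hD$ then misses a dense orbit, so it is empty too. Lemma 10, together with the symmetric argument, gives
$$p_\theta q_\theta>0\ \Rightarrow\ p_\theta+q_\theta+Q'\le1,\qquad\quad p_\theta q'_\theta>0\ \Rightarrow\ p_\theta+q'_\theta+Q\le1. \tag{7}$$

Put $s_\theta=1-p_\theta-q_\theta$ and $\kappa=\min\{Q',1-Q\}$. We claim that
$$s_\theta\ge\kappa(1-p_\theta),\qquad p_\theta q'_\theta\le\kappa p_\theta,\qquad p_\theta q'_\theta\le s_\theta. \tag{8}$$
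The first inequality has three cases.

- If $q_\theta=0$, then $s_\theta=1-p_\theta$.
- If $p_\theta=0$, then $s_\theta\ge1-Q$.
- Otherwise, $s_\theta\ge Q'$ by (7).

The other two inequalities are immediate if $p_\theta q'_\theta=0$. If not, (7) gives $q'_\theta\le1-p_\theta-Q$, which is at most both $1-Q$ and $s_\theta$. Since also $q'_\theta\le Q'$, the claim follows.

Let $s=1-p-q$ and $s'=1-p-q'$. Integrating (8) gives $s\ge\kappa(1-p)$, $\sigma'\le\kappa p$ and $\sigma'\le s$. Therefore
$$\sigma'=(1-p)\sigma'+p\sigma'\le p\kappa(1-p)+ps\le2ps.$$
By symmetry, $\sigma\le2ps'$. Finally,
$$p(q+q'-2qq')-p^2(q+q')=p\big[qs+q's'+(q-q')^2\big]\ge\tfrac12(q\sigma'+q'\sigma),$$
which is (3). ∎

## Appendix D: Proofs for five qubits

Use the Fourier transform $\hat f(\xi)=\int_{\mathbb C}f(z)e^{-\mathrm i\operatorname{Re}(\xi z)}\,dz$. Since $U$ has area $4$, Plancherel's theorem gives $\|\hat f_i\|_2=2\pi\|f_i\|_2\le4\pi$. Hence $\hat f_1\hat f_2$ and $\hat f_3\hat f_4$ each have $L^1$ norm at most $16\pi^2$.

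**Proof of Lemma 6.** We have $k_\tau(t)=(2\pi)^{-2}\int e^{-\tau|\xi|^2}e^{-\mathrm i\operatorname{Re}(\xi t)}\,d\xi$. Substituting $t=L(z)$ and using Fubini's theorem,
$$H_f(\tau)=\frac1{(2\pi)^2}\int e^{-\tau|\xi|^2}g(\xi)\,d\xi,\qquad g(\xi)=\hat f_1(\xi)\hat f_2(\xi)\int f_5(w)\,\hat f_3(w\xi)\hat f_4(w\xi)\,dw.$$
For $\xi\ne0$, the substitution $\zeta=w\xi$ has Jacobian $|\xi|^2$, so
$$|\xi|^2g(\xi)=\hat f_1(\xi)\hat f_2(\xi)\int f_5(\zeta/\xi)\,\hat f_3(\zeta)\hat f_4(\zeta)\,d\zeta.$$
Since $0\le f_5\le1$, it follows that $\int|\xi|^2|g(\xi)|\,d\xi\le(16\pi^2)^2$. The function $g$ is bounded, so it is integrable as well.

By dominated convergence, $H_f$ is continuously differentiable on $[0,\infty)$, with $|H_f'|\le(16\pi^2)^2/(2\pi)^2=64\pi^2$. Moreover,
$$H_f'(0)=-\frac1{(2\pi)^2}\iint\hat f_1(\xi)\hat f_2(\xi)\,\hat f_3(\zeta)\hat f_4(\zeta)\,f_5(\zeta/\xi)\,d\zeta\,d\xi. \tag{9}$$
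∎

**Proof of Lemma 7.** The convolutions $F_{12}=f_1*f_2$ and $F_{34}=f_3*f_4$ are continuous, nonnegative and compactly supported. The image under $L$ of the measure $\prod_if_i(z_i)\,dz$ has the bounded continuous density
$$G_f(t)=\int f_5(w)\int F_{12}(t-wv)\,F_{34}(v)\,dv\,dw. \tag{10}$$
Thus $H_f(\tau)=\int k_\tau(t)G_f(t)\,dt$ and $H_f(0)=G_f(0)$.

Suppose $G_f(0)=0$. Then almost every $w$ with $f_5(w)>0$ makes the inner integral in (10) vanish at $t=0$. By continuity, such a $w$ satisfies
$$F_{12}(-wv)\,F_{34}(v)=0\quad\text{for all }v. \tag{11}$$
Let $E_5$ be the set of these $w$. For $i\le4$, let $E_i$ be the set of points of $\{f_i>0\}$ at which that set has Lebesgue density one. Each $f_i$ vanishes almost everywhere outside $E_i$.

If $z_1\in E_1$ and $z_2\in E_2$, then $f_1(z_1+y)f_2(z_2-y)>0$ on a set of $y$ of positive measure, so $F_{12}(z_1+z_2)>0$. Likewise $F_{34}>0$ on $E_3+E_4$. It follows that $L$ has no zero in $E_1\times\dots\times E_5$, since a zero would contradict (11) with $w=z_5$ and $v=z_3+z_4$.

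Choose increasing compact sets $K_i^m\subseteq E_i$ that exhaust $E_i$ up to a null set, and let $f_i^m=f_i1_{K_i^m}$. On the compact set $\prod_iK_i^m$, the function $|L|$ is bounded away from zero. Hence $H_{f^m}(\tau)$ vanishes faster than any power of $\tau$ as $\tau\to0$, and $H_{f^m}'(0)=0$.

Now let $m\to\infty$. Each $f_i^m$ converges to $f_i$ in $L^2$, so $\hat f_1^m\hat f_2^m\to\hat f_1\hat f_2$ and $\hat f_3^m\hat f_4^m\to\hat f_3\hat f_4$ in $L^1$. Also $f_5^m(\zeta/\xi)\to f_5(\zeta/\xi)$ boundedly, for almost every $(\xi,\zeta)$. By (9), $H_f'(0)=\lim_mH_{f^m}'(0)=0$. ∎

**Proof of Theorem 5.** Suppose that $M_n$ is bounded along a subsequence. Let $\mathcal F$ be the set of measurable functions $U\to[0,1]$, modulo null sets, with the weak topology of $L^2(U)$. It is compact and metrizable.

For $z\in U$, let $[z]\in X^{(n)}$ be the point obtained by rounding both coordinates down. Send an instruction $(S_1,\dots,S_5)$ to the element of $\mathcal F^5$ given by
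$$f_i(z)=\tfrac13\big(1+|[z]|^2\big)\,1_{S_i}([z]).$$
Take the image of a measure attaining $M_n$, and multiply it by $4\cdot3^5$. By (4), the resulting measure $\mu_n$ satisfies
$$\int\prod_if_i(z_i)\,d\mu_n(f)=\big|L([z_1],\dots,[z_5])\big|^2.$$
These measures have bounded mass, so a further subsequence converges weakly to a finite measure $\mu$ on $\mathcal F^5$.

Fix $\tau>0$. By the Stone–Weierstrass theorem, $k_\tau\circ L$ is a uniform limit on $\bar U^5$ of sums of products of one-variable functions. So $f\mapsto H_f(\tau)$ is continuous on $\mathcal F^5$, and we may pass to the limit:
$$\int H_f(\tau)\,d\mu(f)=\int_{U^5}k_\tau(L(z))\,|L(z)|^2\,dz=\int k_\tau(t)\,|t|^2\,G_{\mathbf 1}(t)\,dt.$$
Here $\mathbf 1=(1_U,\dots,1_U)$. By (10), $G_{\mathbf 1}$ is bounded and continuous. Also $G_{\mathbf 1}(0)>0$, because the integrand in (10) is positive for $w$ and $v$ near $0$. Since $\int k_\tau(t)|t|^2\,dt=4\tau$, rescaling $t$ by $\sqrt\tau$ gives
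$$\lim_{\tau\to0}\frac1\tau\int H_f(\tau)\,d\mu(f)=4\,G_{\mathbf 1}(0)>0. \tag{12}$$

In particular, $\int H_f(\tau)\,d\mu\to0$. Each $H_f$ is nonnegative, so Fatou's lemma gives $H_f(0)=0$ for almost every $f$. For these $f$, Lemma 6 gives $0\le H_f(\tau)/\tau\le64\pi^2$, and Lemma 7 gives $H_f(\tau)/\tau\to0$. Because $\mu$ is finite, dominated convergence shows that the limit in (12) is zero. This contradiction proves that $M_n\to\infty$. ∎
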